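\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,float}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\KL}{KL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Optimal Rounding of the Semidefinite Relaxations for Vertex Cover\\
{\large With applications to the Lov\'asz theta function and vector coloring}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm for minimum-weight vertex cover
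with approximation ratio $2-\Omega\Big(\sqrt{\frac{\log\log n}{\log n}}\Big)$.
This improves the ratio $2-\Omega(1/\sqrt{\log n})$ obtained by Karakostas in 2005,
and it meets the known integrality gap of his relaxation.

The rounding argument has two further consequences.
The Lov\'asz theta relaxation of vertex cover has integrality gap
$2-(2+o(1))\frac{(\log\log n)^2}{\log n}$.
Graphs of vector chromatic number $2+\eps$ can be colored with
$n^{(1/2+o(1))\eps/\log(1/\eps)}$ colors, and this exponent is sharp.
\end{abstract}

\paragraph{AI Disclosure.}
The proofs and text of this paper were produced by an AI model (Claude).

\section{Introduction}

Let $G=(V,E)$ be a graph on $V=\{1,\ldots,n\}$ with positive vertex weights $w_i$.
A \defn{vertex cover} is a set of vertices that meets every edge,
and $\vc(G)$ denotes the least weight of such a set.
The \defn{theta relaxation} of $\vc(G)$ is
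\begin{equation}\label{eq:sdp}
\begin{array}{rcll}
\sd(G)&:=&\displaystyle\min\ \sum_{i\in V}w_i\,\frac{1+\ip{v_0}{v_i}}2\\[3ex]
&\text{subject to}&\ip{v_0-v_i}{v_0-v_j}=0&\forall ij\in E,\\
&&\|v_i\|=1&\forall i\in V\cup\{0\}.
\end{array}
\end{equation}
A cover corresponds to setting $v_i=v_0$ on its vertices and $v_i=-v_0$ elsewhere.
A set of vectors $X$ satisfies the \defn{triangle inequalities} if
$\|x-z\|^2\leq\|x-y\|^2+\|y-z\|^2$ for all $x,y,z\in X$.
Requiring this of $\{\pm v_0,\ldots,\pm v_n\}$ gives the
\defn{triangle relaxation}, whose value we call $\sd^\triangle(G)$.
Thus $\sd(G)\leq\sd^\triangle(G)\leq\vc(G)$.\footnote{Norms are Euclidean and
logarithms are natural. As is customary, we disregard numerical precision in
solving semidefinite programs and sampling Gaussians.}

A $2$-approximation to $\vc(G)$ can be found in linear time~\cite{BE81}.
Any smaller constant ratio is hard under the Unique Games Conjecture~\cite{KR08},
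and a recent preprint proves that it is NP-hard~\cite{Ope26}.
What remains is the size of the lower-order term.
Bar-Yehuda and Even~\cite{BE85} and Monien and Speckenmeyer~\cite{MS85}
achieved $2-\Omega\big(\frac{\log\log n}{\log n}\big)$.
Halperin~\cite{Hal02} rounded the theta relaxation to get
$2-(2-o(1))\frac{\log\log n}{\log n}$.
In 2005, Karakostas~\cite{Kar09} rounded the triangle relaxation
with the structure theorem of Arora, Rao, and Vazirani~\cite{ARV09}
to get $2-\Omega(1/\sqrt{\log n})$.
To our knowledge, that ratio has not been improved since.

In the other direction, Hatami, Magen, and Markakis~\cite{HMM08},
building on Charikar~\cite{Cha02}, gave graphs with
$\vc(G)/\sd^\triangle(G)\geq2-O\Big(\sqrt{\frac{\log\log n}{\log n}}\Big)$.
We show that their bound has the right order.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that,
given a vertex-weighted graph $G$ on $n\geq n_0$ vertices,
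finds with probability at least $2/3$ a vertex cover of weight at most
\[
\left(2-\frac16\sqrt{\frac{\log\log n}{\log n}}\right)\sd^\triangle(G).
\]
Here $n_0$ is a universal constant.
\end{theorem}

We have not optimized the constant $1/6$.
Whether a stronger relaxation gives a better order remains open.

\subsection{Applications}

Without the triangle inequalities, our argument is sharp even in its leading constant.
We record two instances of this.

\subsubsection{The Theta Relaxation}

Kleinberg and Goemans~\cite{KG98} observed that $\sd(G)=n-\vartheta(G)$ for unit weights,
where $\vartheta$ is the Lov\'asz theta function.
They also proved that the integrality gap of \eqref{eq:sdp} tends to $2$.
Halperin's algorithm shows that it stays below $2$ by
$\Omega\big(\frac{\log\log n}{\log n}\big)$.
The true distance is larger by another factor of $\log\log n$.

\begin{theorem}\label{thm:theta}
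Over graphs on $n$ vertices, with or without weights,
the largest value of $\vc(G)/\sd(G)$ is
\[
2-(2+o(1))\frac{(\log\log n)^2}{\log n}.
\]
\end{theorem}

\subsubsection{Vector Coloring}

For a real $q\geq2$, a graph is \defn{vector $q$-colorable} if its vertices can be given
unit vectors with $\ip{v_i}{v_j}\leq-\frac1{q-1}$ on every edge.
Karger, Motwani, and Sudan~\cite{KMS98} color such a graph with
$\widetilde O(\Delta^{1-2/q})$ colors, where $\Delta$ is the maximum degree.
Feige, Langberg, and Schechtman~\cite{FLS04} proved that this power of $\Delta$ is necessary.
For $q=2+\eps$, the resulting power of $n$ is about $\eps/2$.
We determine the correct power of $n$.

\begin{theorem}\label{thm:color}
Every vector $(2+\eps)$-colorable graph on $n$ vertices can be colored
in randomized polynomial time with
\[
n^{\left(\frac12+o(1)\right)\frac{\eps}{\log(1/\eps)}}
\]
colors, and some such graphs require
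$n^{\left(\frac12-o(1)\right)\frac{\eps}{\log(1/\eps)}}$ colors.
Here $o(1)$ tends to $0$ with $\eps$, and $n$ is sufficiently large in terms of $\eps$.
\end{theorem}

\subsection{Proof Overview}

As in~\cite{Hal02,Kar09}, we begin by disposing of the vertices
on which the relaxation has a clear preference.
The next lemma is Halperin's reduction.
We include its proof in Section~\ref{sec:main}.

\begin{lemma}[\cite{Hal02}]\label{lem:halperin}
Let $(v_i)$ be feasible for \eqref{eq:sdp} with value $s$, let $0<\eps<1$,
and let $V_0:=\{i\in V:|\ip{v_0}{v_i}|<\eps\}$.
Every edge $ij$ inside $V_0$ has $\|v_i+v_j\|^2\leq4\eps$.
From any independent set $I\subset V_0$ with $w(I)\geq2\eps\,w(V_0)$,
one can compute a vertex cover of weight at most $\frac2{1+\eps}s$.
\end{lemma}

To find $I$, we use the threshold rounding of~\cite{KMS98,ACC06}.
It keeps the vertices whose projection on a Gaussian vector exceeds a threshold $t$,
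and then deletes a maximal matching among them.
Since $I$ may be small, we can afford $t=\Theta(\sqrt{\log\log n})$.
If the rounding fails, we are left with a family of matchings indexed by the Gaussian.
Each matched pair gives points $v_i$ and $-v_j$ that are close in space
but whose projections differ by $2t$.

Our analysis of this family comes from Spalding-Jamieson's recent work
on embedding Euclidean metrics into the line~\cite{SJ26}.
He links Gaussian-indexed matchings into a stationary reversible walk,
and compares each Gaussian with a copy shifted along the displacement of the walk.
Step $i$ then accounts for an amount of information proportional to $1/i$,
and the total cannot exceed $\log n$.
We make two changes to this argument.

The first change is forced by the large threshold.
Our matchings cover only a $\mu=\Theta(\eps)$ fraction of the weight,
and applying the lemma of~\cite{SJ26} directly would lose a factor of $\mu$.
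We instead condition the walk on being matched at every step.
This costs $\log(1/\mu)\approx t^2/2$ in relative entropy,
which the larger projections pay for.
The harmonic sum that results gives Theorems~\ref{thm:theta} and~\ref{thm:color}.

The second change uses the triangle inequalities.
They bound the displacement of every walk, so the steps need not be independent.
We therefore obtain each Gaussian by a short shift of the previous one,
chosen so that the walk stays stationary.
All steps now push in a common direction, and the harmonic sum
$\sum_{i\leq r}1/i$ is replaced by $r$.
This gives Theorem~\ref{thm:main}.

Chaining matchings along nearby directions goes back to~\cite{ARV09,Lee05,She09},
and it was used at large thresholds for $3$-coloring in~\cite{ACC06}.
The closest earlier result is due to Chang, Naor, and Ren~\cite{CNR24},
whose random zero sets give a form of the Arora--Rao--Vazirani theorem with Gaussian tails.
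Applied to the pairs $\pm v_i$, their theorem gives another route to the independent set in
Corollary~\ref{cor:rounding}(b) below, with an unspecified constant.
We have not seen the consequence for vertex cover stated,
and our proof does not use their theorem.

\section{A Matching Lemma for Rare Events}

Let $g$ be a random vector in $\RR^k$, and let $W$ be a random variable with finitely many values.
We measure how far $g$ is from Gaussian, once $W$ is known, by
\[
D(g\mid W):=\sum_a\Pr(W=a)\,
\KL\big(\operatorname{law}(g\mid W=a)\,\big\|\,\mathcal N(0,I_k)\big),
\]
where $\KL$ is relative entropy.
All three theorems rest on the following statement.

\begin{lemma}\label{lem:matching}
Let $X\subset\RR^k$ have size $N$, and let $\delta,\tau,\kappa>0$.
Let $(g,x,y)$ be a random element of $\RR^k\times X\times X$ such that
\begin{enumerate}
\item[(i)] $(x,y)$ and $(y,x)$ have the same law,
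\item[(ii)] $\|x-y\|\leq\delta$ and $\ip g{x-y}\geq\tau$ almost surely, and
\item[(iii)] $D(g\mid x)\leq\kappa$ and $D(g\mid y)\leq\kappa$.
\end{enumerate}
Let $r\geq1$ be an integer with $\tau_r:=\tau-\delta\sqrt{8\kappa r}\geq0$.
Then
\begin{equation}\label{eq:harmonic}
\log N\geq\frac{\tau_r^2}{2\delta^2}\sum_{i=1}^r\frac1i.
\end{equation}
If $X$ satisfies the triangle inequalities, then
\begin{equation}\label{eq:linear}
\log N\geq\frac{\tau_r^2}{2\delta^2}\cdot r.
\end{equation}
\end{lemma}

\begin{corollary}\label{cor:rounding}
For every $\eta>0$ there is a $c>0$ such that the following holds for all $\delta,\mu\in(0,c]$.
Let $G=(V,E)$ be a vertex-weighted graph with at most $n$ vertices.
Let $(v_i)_{i\in V}$ be unit vectors with $\|v_i+v_j\|\leq\delta$ for all $ij\in E$.
Assume that either
\begin{enumerate}
\item[(a)] $\displaystyle\log\frac1\mu\geq(1+\eta)\frac{\delta^2\log(2n)}{8\log(1/\delta)}$, or
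\item[(b)] $\{\pm v_i\}_{i\in V}$ satisfies the triangle inequalities and
$\displaystyle\log\frac1\mu\geq(1+\eta)\,4\delta^4\log(2n)$.
\end{enumerate}
Then an independent set of weight at least $\mu\,w(V)$ can be found
in time $\operatorname{poly}(n,1/\mu)$, with probability at least $1-e^{-n}$.
\end{corollary}

The two bounds of Lemma~\ref{lem:matching} each use one classical result.
For \eqref{eq:harmonic}, it is the fact that Hilbert space has Markov type $2$.

\begin{lemma}[\cite{Bal92}]\label{lem:markov}
A stationary reversible Markov chain $x_0,x_1,\ldots$ on a finite subset of $\RR^k$
satisfies $\EX\|x_i-x_0\|^2\leq i\,\EX\|x_1-x_0\|^2$ for all $i\geq0$.
\end{lemma}

For \eqref{eq:linear}, it is Talagrand's transportation inequality.

\begin{lemma}[\cite{Tal96}]\label{lem:talagrand}
For every probability measure $\nu$ on $\RR^k$, there is a coupling of
$g\sim\nu$ and $\gamma\sim\mathcal N(0,I_k)$ with
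$\EX\|g-\gamma\|^2\leq2\KL(\nu\,\|\,\mathcal N(0,I_k))$.
\end{lemma}

Informally, each step of the walk advances by $\tau$ in the direction of its Gaussian.
By (iii), knowing one position of the walk biases that Gaussian
by a vector of length $O(\sqrt\kappa)$.
Within $r$ steps the walk moves about $\delta\sqrt r$,
so the bias costs $O(\delta\sqrt{\kappa r})$ and leaves a net advance of $\tau_r$.
In our applications $\tau^2$ and $\kappa$ are comparable,
so $r$ can be of order $1/\delta^2$ however rare the matchings are.

Lemma~\ref{lem:matching} and Corollary~\ref{cor:rounding} are proved in
Appendix~\ref{sec:proofs}.

\section{Main Rounding Result}\label{sec:main}

\begin{proof}[Proof of Lemma~\ref{lem:halperin}]
Write $a_i:=\ip{v_0}{v_i}$ and $V_+:=\{i\in V:a_i\geq\eps\}$.
On an edge $ij$, the constraint in \eqref{eq:sdp} says that
$\ip{v_i}{v_j}=a_i+a_j-1$. Therefore
\[
0\leq\|v_i+v_j\|^2=2(a_i+a_j).
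\]
This proves the first claim.
It also shows that every neighbor of a vertex with $a_i\leq-\eps$ lies in $V_+$.
Hence $V_+\cup(V_0\setminus I)$ is a vertex cover.
Since $(1-2\eps)(1+\eps)\leq1-\eps$, its weight is at most
\[
w(V_+)+(1-2\eps)w(V_0)
\leq\frac2{1+\eps}\left(\frac{1+\eps}2w(V_+)+\frac{1-\eps}2w(V_0)\right)
\leq\frac2{1+\eps}s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Solve the triangle relaxation, and set
\[
\eps:=\sqrt{\frac{\log\log n}{130\log n}},\qquad
\delta:=2\sqrt\eps,\qquad
\mu:=2\eps.
\]
As $n\to\infty$, both $\delta$ and $\mu$ tend to $0$, and
\[
\log\frac1\mu=\left(\frac12-o(1)\right)\log\log n,
\qquad
4\delta^4\log(2n)=\left(\frac{64}{130}+o(1)\right)\log\log n.
\]
Let $V_0$ be as in Lemma~\ref{lem:halperin}.
Since $1.01\cdot\frac{64}{130}<\frac12$,
Corollary~\ref{cor:rounding}(b) with $\eta=0.01$ applies to $G[V_0]$ for large $n$.
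It finds an independent set of weight at least $2\eps\,w(V_0)$ in polynomial time.
Lemma~\ref{lem:halperin} turns this set into a cover of weight at most
\[
\frac2{1+\eps}\sd^\triangle(G)=\big(2-(2-o(1))\eps\big)\sd^\triangle(G).
\]
The theorem follows because $2/\sqrt{130}>1/6$.
\end{proof}

\section{The Theta Relaxation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:theta}]
Fix $0<\eta<1/2$. Take an optimal solution of \eqref{eq:sdp}, and set
\[
\eps:=(1-2\eta)\frac{(\log\log n)^2}{\log n},\qquad
\delta:=2\sqrt\eps,\qquad
\mu:=2\eps.
\]
Then $\log(1/\mu)=(1-o(1))\log\log n$, while
\[
\frac{\delta^2\log(2n)}{8\log(1/\delta)}
=\frac{\eps\log(2n)}{\log(1/(4\eps))}
=(1-2\eta+o(1))\log\log n.
\]
So Corollary~\ref{cor:rounding}(a) applies to $G[V_0]$ for large $n$,
and Lemma~\ref{lem:halperin} gives $\vc(G)\leq(2-(2-o(1))\eps)\sd(G)$.
Now let $\eta\to0$.
\end{proof}

For the lower bound, we join nearly antipodal points of a sphere, as in~\cite{FLS04}.
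Let $\sigma$ be the uniform probability measure on the unit sphere $S^{d-1}$.
The following consequence of isoperimetry is standard.

\begin{lemma}\label{lem:sphere}
Let $0<h<1$. Every Borel set $H\subset S^{d-1}$ with $\sigma(H)>e^{-dh^2/2}$
contains points $\theta,\theta'$ with $\|\theta+\theta'\|\leq2h$.
\end{lemma}

\begin{proof}
After passing to a subset, we may take $H$ to be compact.
The cap $\{\theta:\theta_1\geq h\}$ has measure at most $e^{-dh^2/2}$.
Among sets of a given measure, caps have the smallest neighborhoods
(see~\cite[Lectures~2 and~8]{Bal97} for both facts).
So the points within geodesic distance $\arcsin h$ of $H$ have measure more than $1/2$,
and two of them are antipodal.
This gives $\theta,\theta'\in H$ with $\theta$ and $-\theta'$ at geodesic distance
at most $2\arcsin h$, and hence at Euclidean distance at most $2h$.
\end{proof}

The edge constraints of \eqref{eq:sdp} are equalities,
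so we want all edges to have exactly the same length.
To arrange this, we use integer points and append a small cube that makes up
any shortfall in length.
The theorem of Frankl and R\"odl shows that the cube can always do so.

\begin{lemma}[{\cite[Theorem~1.4]{FR87}}]\label{lem:fr}
For every $0<\beta<1/4$ there is a $c>0$ with the following property.
Let $\mathcal A,\mathcal B$ be families of subsets of an $M$-element set
with $|\mathcal A||\mathcal B|>(4-c)^M$.
Then for every integer $l\in[\beta M,(1/2-\beta)M]$,
there are $A\in\mathcal A$ and $B\in\mathcal B$ with $|A\cap B|=l$.
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:theta}]
Fix $0<\eta<1/2$. For large $n$, set
\[
d:=\left\lfloor\frac{(2-\eta)\log n}{\log\log n}\right\rfloor,\quad
h:=\sqrt{\frac{2\log d}d},\quad
R:=\left\lceil\frac d{(\log d)^{1/4}}\right\rceil,\quad
m:=\left\lceil2(1+2\eta)h^2R^2\right\rceil.
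\]
Note that $h^2R^2=(2+o(1))d\sqrt{\log d}$.

We first round each $\theta\in S^{d-1}$ to a point $\rho(\theta)\in\ZZ^{d+4}$ of norm exactly $R$.
Round every coordinate of $R\theta$ toward zero.
Then move the coordinates away from zero by $1$, one after another
and following the signs of $\theta$, and stop just before the norm would exceed $R$.
The process does stop, because moving all coordinates gives norm more than $R$.
Each move adds at most $2R+1$ to the squared norm,
so the resulting $z\in\ZZ^d$ has $0\leq R^2-\|z\|^2\leq2R$.
Write this integer as a sum of four squares in some fixed way,
and append the four roots to $z$ to form $\rho(\theta)$. Then
\begin{equation}\label{eq:rounding-error}
\|\rho(\theta)-(R\theta,\mathbf0)\|^2\leq d+2R\leq4d.
\end{equation}
Let $Y$ be the image of $\rho$.
The unit cubes centered at the possible points $z$ lie in a ball of radius $R+\sqrt d$.
Hence $|Y|\leq(O(R/\sqrt d))^d\leq d^{d/2}$ for large $d$.

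The vertices of our graph are the pairs $(x,A)$ with $x\in Y$ and $A\in\binom{[4m]}{2m}$.
Give $(x,A)$ the weight $\sigma(\rho^{-1}(x))/\binom{4m}{2m}$,
so that the total weight is $1$, and discard vertices of weight zero.
Put $U_{x,A}:=(x,\mathbf1_A-\frac12\mathbf1)$, which has squared norm $R^2+m$.
Join $(x,A)$ to $(x',B)$ when
\begin{equation}\label{eq:edge}
\|U_{x,A}+U_{x',B}\|^2=\|x+x'\|^2+2|A\cap B|=2m.
\end{equation}

On an edge we have $\ip{U_{x,A}}{U_{x',B}}=-R^2$.
Let $v_0$ be a unit vector orthogonal to all the $U_{x,A}$, and define
\[
a:=\frac m{2R^2+m},\qquad
v_{x,A}:=av_0+\sqrt{\frac{1-a^2}{R^2+m}}\;U_{x,A}.
\]
These are unit vectors. Since $\frac{1-a}{1+a}=\frac{R^2}{R^2+m}$, every edge satisfies
\[
\ip{v_0-v_{x,A}}{v_0-v_{x',B}}=(1-a)^2-(1-a^2)\frac{R^2}{R^2+m}=0.
\]
So they form a solution of \eqref{eq:sdp} with value $(1+a)/2$,
where $a\leq(1+2\eta+o(1))h^2$.

Next, we claim that every vertex set $I$ of weight more than $2/d$ contains an edge.
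Call $x\in Y$ \emph{heavy} if $(x,A)\in I$ for at least a $1/d$ fraction of the sets $A$.
The points $\theta$ with $\rho(\theta)$ heavy have measure more than $1/d=e^{-dh^2/2}$.
By Lemma~\ref{lem:sphere} and \eqref{eq:rounding-error}, there are heavy $x,x'$ with
\[
\|x+x'\|\leq2hR+4\sqrt d=(2+o(1))hR.
\]
The number $l:=m-\frac12\|x+x'\|^2=m-R^2-\ip x{x'}$ is an integer.
Since $(1-\eta)(1+2\eta)>1$, it lies in $[\eta m,m]$ for large $d$.
The families $\{A:(x,A)\in I\}$ and $\{B:(x',B)\in I\}$ each have at least
$2^{4m}/(d(4m+1))$ members, and $d\leq m$.
So Lemma~\ref{lem:fr}, with $M=4m$ and $\beta=\eta/4$,
finds members with $|A\cap B|=l$.
They satisfy \eqref{eq:edge}, which proves the claim.

Finally, we remove the weights.
Let $N$ be the number of vertices, and replace each vertex of weight $w$ by
$\lceil dNw\rceil$ nonadjacent twins with the same vector.
The new graph $G$ has between $dN$ and $(d+1)N$ vertices,
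and its independent sets have at most $dN\cdot\frac2d+N=3N$ vertices.
Therefore
\[
\frac{\vc(G)}{\sd(G)}
\geq\frac{2(1-3/d)}{1+a}
\geq2-2a-\frac6d
\geq2-\left(\frac{4(1+2\eta)}{2-\eta}+o(1)\right)\frac{(\log\log n)^2}{\log n}.
\]
Also, $(d+1)N\leq(d+1)d^{d/2}2^{4m}=e^{(1/2+o(1))d\log d}\leq n$.
Pad $G$ with isolated vertices, and let $\eta\to0$.
\end{proof}

\section{Vector Coloring}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Fix $0<\eta<1/2$, let $\eps$ be small in terms of $\eta$, and let $n$ be large in terms of $\eps$.

A vector $(2+\eps)$-coloring can be found by semidefinite programming,
and it has $\|v_i+v_j\|^2\leq2\eps$ on every edge.
Set $\delta:=\sqrt{2\eps}$ and $\mu:=(2n)^{-\beta}$, where
\[
\beta:=(1+\eta)\frac{\delta^2}{8\log(1/\delta)}
=(1+\eta)\frac\eps{2\log(1/(2\eps))}.
\]
Corollary~\ref{cor:rounding}(a), with unit weights,
finds an independent set containing a $\mu$ fraction of any induced subgraph.
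Repeatedly give such a set a new color and delete it.
This uses at most $1+(2n)^\beta\log n$ colors,
and it fails with probability at most $ne^{-n}$.

The lower bound uses the sphere graphs of~\cite{FLS04}.
Now set $\delta:=\sqrt{2\eps/(1+\eps)}$ and $d:=\lfloor\log n/\log(3/(\eta\delta))\rfloor$.
Let $Y$ be an $\eta\delta$-net of $S^{d-1}$ with at most $(3/(\eta\delta))^d\leq n$ points.
Join $x,y\in Y$ when $\|x+y\|\leq\delta$.
The points themselves form a vector $(2+\eps)$-coloring.
Given a proper coloring of $Y$, color each point of the sphere like its nearest net point.
Two points of the same color then have $\|\theta+\theta'\|>\delta-2\eta\delta$.
By Lemma~\ref{lem:sphere} with $h=(1/2-\eta)\delta$,
each color has measure at most $e^{-dh^2/2}$.
So the number of colors is at least
\[
e^{dh^2/2}=n^{\left(\frac{(1-2\eta)^2}2-o(1)\right)\frac\eps{\log(1/\eps)}}.
\]
Since $\eta$ was arbitrary, both bounds follow.
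\end{proof}

\appendix

\section{Proofs of the Lemma and Its Corollary}\label{sec:proofs}

The corollary is proved by analyzing Algorithm~\ref{alg:round}.
Its loop is the edge packing of Bar-Yehuda and Even~\cite{BE81},
which serves as a weighted maximal matching.

\begin{algorithm}[H]
\caption{Threshold rounding}\label{alg:round}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\begin{algorithmic}[1]
\Require A graph $G=(V,E)$, weights $w_i$, unit vectors $v_i\in\RR^k$, and a threshold $t>0$.
\Ensure An independent set $I_\gamma$.
\State Sample $\gamma\sim\mathcal N(0,I_k)$ and set
$S_\gamma\gets\{i\in V:\ip\gamma{v_i}\geq t\}$.
\State Set $\ell_\gamma(i)\gets0$ for all $i\in V$ and $z_\gamma(ij)\gets0$ for all $ij\in E$.
\For{each edge $ij$ inside $S_\gamma$, in a fixed order}
\State Set $z_\gamma(ij)\gets\min\{w_i-\ell_\gamma(i),\,w_j-\ell_\gamma(j)\}$.
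\State Add $z_\gamma(ij)$ to both $\ell_\gamma(i)$ and $\ell_\gamma(j)$.
\EndFor
\State \Return $I_\gamma:=\{i\in S_\gamma:\ell_\gamma(i)<w_i\}$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Corollary~\ref{cor:rounding}]
Scale the weights so that $w(V)=1$.
Run Algorithm~\ref{alg:round} with the threshold $t$ defined by
$\Pr(\mathcal N(0,1)\geq t)=4\mu$. Then $\EX\,w(S_\gamma)=4\mu$.
At the end of the loop, $\ell_\gamma(i)\leq w_i$ for all $i$,
and equality holds at some endpoint of each edge inside $S_\gamma$.
So $I_\gamma$ is independent.

It suffices to show that $\EX\,w(I_\gamma)\geq2\mu$.
Since $w(I_\gamma)\leq1$, this gives $\Pr(w(I_\gamma)\geq\mu)\geq\mu$,
and we return the best of $\lceil n/\mu\rceil$ independent runs.

Suppose instead that $\EX\,w(I_\gamma)<2\mu$. Then
\[
Z:=\EX\sum_{i\in V}\ell_\gamma(i)
\geq\EX\,w(S_\gamma)-\EX\,w(I_\gamma)>2\mu.
\]
Let $(g',i,j)$ be a random vector together with a random ordered pair of adjacent vertices,
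having density $z_{g'}(ij)/Z$ with respect to the product of $\mathcal N(0,I_k)$
and counting measure.
This is a probability distribution because $\sum_jz_{g'}(ij)=\ell_{g'}(i)$,
and it is unchanged by swapping $i$ and $j$.
With respect to the product of $\mathcal N(0,I_k)$ and $w$,
the pair $(g',i)$ has density $\ell_{g'}(i)/(w_iZ)\leq1/Z$.
The chain rule for relative entropy gives
\[
D(g'\mid i)+\KL(\operatorname{law}(i)\,\|\,w)\leq\log\frac1Z.
\]
Hence $D(g'\mid i)=D(g'\mid j)\leq\kappa$, where $\kappa:=\log(1/\mu)$.

Let $\xi\in\{-1,1\}$ be an independent uniform sign, and define
\[
X:=\{\pm v_u:u\in V\},\qquad
(g,x,y):=(\xi g',\ \xi v_i,\ -\xi v_j).
\]
We check the hypotheses of Lemma~\ref{lem:matching} with $\tau:=2t$.
Swapping $i$ with $j$ and negating $\xi$ exchanges $x$ and $y$, which gives (i).
For (ii), we have $\|x-y\|=\|v_i+v_j\|\leq\delta$ and
$\ip g{x-y}=\ip{g'}{v_i+v_j}\geq2t$, since $i,j\in S_{g'}$.
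For (iii), $x$ is determined by $(\xi,i)$, so convexity of relative entropy and
symmetry of the Gaussian give
$D(g\mid x)\leq D(g\mid\xi,i)=D(g'\mid i)\leq\kappa$.
The same holds for $y$.

Below, $o(1)$ denotes a quantity that tends to $0$ as $\max\{\delta,\mu\}\to0$.
The Gaussian tail is $e^{-(1+o(1))t^2/2}$, so $t=(1+o(1))\sqrt{2\kappa}$ and
\[
\tau_r=\sqrt{8\kappa}\,\big(1+o(1)-\delta\sqrt r\big).
\]
In case (a), take $r:=\lceil1/(\delta^2\log(1/\delta))\rceil$.
Then $\delta\sqrt r=o(1)$ and $\sum_{i\leq r}1/i\geq\log r=(2-o(1))\log(1/\delta)$.
Since $|X|\leq2n$,
\[
\log(2n)\geq(1-o(1))\frac{8\kappa\log(1/\delta)}{\delta^2}
\qquad\text{by \eqref{eq:harmonic}}.
\]
In case (b), take $r:=\lceil1/(4\delta^2)\rceil$.
Then $\delta\sqrt r=\frac12+o(1)$ and $\tau_r^2=(2+o(1))\kappa$, so
\[
\log(2n)\geq(1-o(1))\frac\kappa{4\delta^4}
\qquad\text{by \eqref{eq:linear}}.
\]
When $c$ is small enough in terms of $\eta$, each of these contradicts
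the assumed lower bound on $\kappa=\log(1/\mu)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matching}]
Write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information.
We use two properties of $D$. The first is the chain rule
\begin{equation}\label{eq:chain}
D(g\mid W,W')=D(g\mid W)+I(g;W'\mid W).
\end{equation}
For the second, suppose that $D(g\mid W)$ is finite and that $b\in\RR^k$ is determined by $W$.
Compare the conditional law of $g$ with a Gaussian shifted by $sb$, for $s\in\RR$:
\[
0\leq\EX\,\KL\big(\operatorname{law}(g\mid W)\,\big\|\,\mathcal N(sb,I_k)\big)
=D(g\mid W)-s\,\EX\ip gb+\frac{s^2}2\EX\|b\|^2.
\]
As this holds for every $s$,
\begin{equation}\label{eq:shift}
|\EX\ip gb|\leq\sqrt{2D(g\mid W)\,\EX\|b\|^2}.
\end{equation}

\medskip\noindent\emph{Proof of \eqref{eq:harmonic}.}
Put $(x_0,x_1):=(x,y)$.
Continue with $x_2,x_3,\ldots$, drawing each from the transition probabilities
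$\Pr(y=\cdot\mid x=\cdot)$ with fresh randomness.
By (i), this Markov chain is stationary and reversible.
By (ii) and Lemma~\ref{lem:markov}, for $i\geq1$,
\begin{equation}\label{eq:displacement}
\EX\|x_0-x_i\|^2\leq i\delta^2
\qquad\text{and}\qquad
\EX\|x_1-x_i\|^2\leq i\delta^2.
\end{equation}
Given $x_1$, the point $x_i$ is independent of $(g,x_0)$.
So $D(g\mid x_1,x_i)=D(g\mid x_1)\leq\kappa$, and
\begin{equation}\label{eq:progress}
\begin{aligned}
\EX\ip g{x_0-x_i}
&=\EX\ip g{x_0-x_1}+\EX\ip g{x_1-x_i}\\
&\geq\tau-\delta\sqrt{2\kappa i}
&&\text{by (ii), \eqref{eq:shift}, and \eqref{eq:displacement}}.
\end{aligned}
\end{equation}

Let $\Delta_i:=H(x_i\mid x_0)-H(x_{i-1}\mid x_0)$.
As in the entropy theory of random walks~\cite{KV83},
this increment is the information that $x_i$ retains about the first step:
\[
\begin{aligned}
I(g;x_i\mid x_0)
&\leq I(x_1;x_i\mid x_0)
&&\text{by data processing}\\
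&=H(x_i\mid x_0)-H(x_i\mid x_1)
&&\text{by the Markov property}\\
&=\Delta_i
&&\text{by stationarity}.
\end{aligned}
\]
By \eqref{eq:chain} and (iii), $D(g\mid x_0,x_i)\leq\kappa+\Delta_i$.
Therefore \eqref{eq:shift} and \eqref{eq:displacement} give
\[
\EX\ip g{x_0-x_i}
\leq\delta\sqrt{2i(\kappa+\Delta_i)}
\leq\delta\sqrt{2\kappa i}+\delta\sqrt{2i\Delta_i}.
\]
For $i\leq r$, comparison with \eqref{eq:progress} yields
$\delta\sqrt{2i\Delta_i}\geq\tau-\delta\sqrt{8\kappa i}\geq\tau_r\geq0$.
Summing the increments,
\[
\log N\geq H(x_r\mid x_0)=\sum_{i=1}^r\Delta_i
\geq\frac{\tau_r^2}{2\delta^2}\sum_{i=1}^r\frac1i.
\]

\medskip\noindent\emph{Proof of \eqref{eq:linear}.}
Let $\pi$ be the common law of $x$ and $y$.
For $a\in X$ with $\pi(a)>0$, let $\alpha_a$ be the law of $g$ given $x=a$,
and let $\beta_a$ be the law of $g$ given $y=a$.
Couple each of them to the same standard Gaussian using Lemma~\ref{lem:talagrand}.
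This gives a coupling $\Gamma_a$ of $\beta_a$ with $\alpha_a$ such that
\begin{equation}\label{eq:coupling}
\EX_{(u,u')\sim\Gamma_a}\|u-u'\|^2
\leq4\KL(\beta_a\,\|\,\mathcal N(0,I_k))+4\KL(\alpha_a\,\|\,\mathcal N(0,I_k)).
\end{equation}

We define a new walk. Draw $(g_1,x_0,x_1)$ from the law of $(g,x,y)$.
Then, for $i=1,\ldots,r-1$:
\begin{enumerate}
\item Draw $g_{i+1}$ as the second coordinate of $\Gamma_{x_i}$,
conditioned on the first coordinate being $g_i$.
\item Draw $x_{i+1}$ from the law of $y$ given $(g,x)=(g_{i+1},x_i)$.
\end{enumerate}
Every triple $(g_i,x_{i-1},x_i)$ has the law of $(g,x,y)$.
Indeed, suppose that this holds for $i$.
Then $x_i\sim\pi$, and $g_i\sim\beta_a$ given $x_i=a$.
The first step makes $g_{i+1}\sim\alpha_a$ given $x_i=a$,
so $(g_{i+1},x_i)$ has the law of $(g,x)$.
The second step then gives the claim for $i+1$.

Given $x_i=a$, the pair $(g_i,g_{i+1})$ has law $\Gamma_a$.
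Averaging \eqref{eq:coupling} over $a\sim\pi$ and using (iii),
\begin{equation}\label{eq:drift}
\EX\|g_{i+1}-g_i\|^2\leq8\kappa.
\end{equation}
Let $b_i:=x_0-x_i$. By (ii) and the triangle inequalities, almost surely
\begin{equation}\label{eq:ball}
\|b_i\|\leq\delta\sqrt r\qquad\text{for all }0\leq i\leq r.
\end{equation}
Also, by \eqref{eq:chain} and (iii),
\begin{equation}\label{eq:budget}
D(g_r\mid x_r,x_0)\leq D(g_r\mid x_r)+H(x_0)\leq\kappa+\log N.
\end{equation}
Putting these together,
\[
\begin{aligned}
r\tau
&\leq\sum_{i=1}^r\EX\ip{g_i}{b_i-b_{i-1}}
&&\text{by (ii)}\\
&=\EX\ip{g_r}{b_r}-\sum_{i=1}^{r-1}\EX\ip{g_{i+1}-g_i}{b_i}
&&\text{since $b_0=\mathbf0$}\\
&\leq\EX\ip{g_r}{b_r}+(r-1)\delta\sqrt{8\kappa r}
&&\text{by \eqref{eq:drift} and \eqref{eq:ball}}\\
&\leq\delta\sqrt{2r(\kappa+\log N)}+(r-1)\delta\sqrt{8\kappa r}
&&\text{by \eqref{eq:shift}, \eqref{eq:ball}, and \eqref{eq:budget}}\\
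&\leq\delta\sqrt{2r\log N}+r\delta\sqrt{8\kappa r}.
\end{aligned}
\]
Thus $0\leq r\tau_r\leq\delta\sqrt{2r\log N}$, and squaring gives \eqref{eq:linear}.
\end{proof}

\end{document}
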